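\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\be}{\begin{equation}} \newcommand{\ee}{\end{equation}}
\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\HH{{\mathbb H}}
\newcommand\E{{\mathbb E}}
\newcommand\X{{\mathcal X}}
\newcommand\G{{\mathcal G}}
\newcommand\N{{\mathcal N}}
\newcommand\jj{{\mathbf j}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}

\begin{document}

\title{An exactly solvable two-dimensional metal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve a two-dimensional network model of Anderson localisation in the symplectic class, with independent scatterers drawn from a fixed law. The localisation length on a cylinder of circumference $n$ is given by an explicit formula. In the isotropic case it is asymptotic to $(2/\pi)\,n\log n$, as predicted by the theory of weak antilocalisation, and the conductance of a square sample tends to infinity in probability. The proof uses stationary measures built from invariant kernels on quaternionic skew-Hermitian matrices.
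\end{abstract}

\maketitle

\section{Introduction}

According to the scaling theory of localisation~\cite{aalr}, an arbitrarily weak random potential turns a two-dimensional electron gas into an insulator. An exception was found in 1980 by Hikami, Larkin and Nagaoka~\cite{hln}. With spin-orbit scattering, that is, in the symplectic symmetry class, the leading quantum correction changes sign, and the conductivity of a sample of size $n$ should grow as
\be\label{hln}
\sigma(n)\sim\frac1\pi\log n
\ee
in units of $e^2/h$. This effect is called weak antilocalisation, and it means that a disordered two-dimensional system can be a metal. The usual criterion for a metal~\cite{mk,ps} is that $\xi_n/n\to\infty$, where $\xi_n$ is the localisation length on a cylinder of circumference $n$. There is ample numerical evidence for a symplectic metal~\cite{aso,em}, but as far as we know its existence has not been proved for any lattice model with independent disorder of fixed strength and range.

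Here we give such a proof. We work with the $\Z_2$ network model of Obuse, Furusaki, Ryu and Mudry~\cite{ofrm}. Each edge of the square lattice carries two counter-propagating modes and a uniform random phase. A wave arriving at a vertex turns one way or the other with probabilities $p$ and $q$, and otherwise goes straight on. We take the pairs $(p,q)$ at different vertices to be independent, with density
\be\label{iso}
\tfrac14\,[(1-p)(1-q)]^{-3/2},\qquad p,q>0,\quad p+q<1 .
\ee
For this model we will show that, for every $n\ge1$,
\be\label{exact}
\frac1{\xi_n}=\frac{\pi}{2n}\;c\frac{d}{dc}\log\int_0^\infty\left[1-\left(\frac{\cosh t-c}{\cosh t+c}\right)^n\right]dt\ \bigg|_{c=1/\sqrt2}.
\ee
Moreover, the positive Lyapunov exponents $1/\xi_n=\gamma_1\le\gamma_2\le\cdots$ satisfy
\be\label{tower}
\gamma_m\sim\frac{(4m-3)\,\pi}{2n\log n},\qquad n\to\infty,
\ee
for each fixed $m$, and the conductance of the $n\times n$ sample tends to infinity in probability. These statements are Theorems~\ref{main}, \ref{asym} and~\ref{cond}, which cover a one-parameter family of anisotropic laws containing \eqref{iso}. For a cylinder made of a symplectic metal with conductivity $\sigma$, the random matrix theory of transport~\cite{been} predicts $\gamma_m=(4m-3)/(2\sigma n)$. So \eqref{tower} confirms \eqref{hln}, including the constant. We do not treat other laws for $(p,q)$, or the spectral type of the model on the whole plane.

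The closest rigorous work we know is of a different nature. For the Chalker--Coddington network, Asch, Bourget and Joye proved localisation on cylinders and computed the mean Lyapunov exponent~\cite{abj1}, and proved localisation in the plane far from the transition~\cite{abj2}. Topology can force some delocalisation, as it does at certain energies in the Landau bands~\cite{gks} and in symplectic wires with an odd number of channels~\cite{ssb}, but it does not produce a large conductance. Delocalisation is known for two-dimensional band matrices whose band width grows as a power of the size~\cite{dyyy}.

The main idea of the proof comes from O'Connell's work on interacting diffusions on positive definite matrices~\cite{noc}. There, a scalar system with a Burke property is lifted to matrices by replacing each factor of its stationary weight with a kernel which is invariant under congruence, and these kernels are diagonalised by power functions. We do the same with skew-Hermitian quaternionic matrices, which here record the current carried by $k$ solutions of the scattering equations. A product of invariant kernels around the cylinder turns out to be a stationary measure for the $k$-plane spanned by these solutions.

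Some other ingredients also have precedents. Special laws of disorder which are preserved by local moves were used by Sepp\"al\"ainen~\cite{sep} for polymers and by Duits and Van Peski~\cite{dvp} for dimers. Stationary measures are obtained from such moves in~\cite{bcy} and, for matrix-valued polymers, in~\cite{bo}. A growth rate is computed by differentiating a normalising constant in~\cite{bar}. Our local move is an integral of Gindikin--Karpelevich type~\cite{gk}.

Section 2 defines the model. The kernels are introduced in Section 3, and in Section 4 they are used to construct stationary measures and to express the Lyapunov exponents as multiple integrals. These are evaluated in Section 5, and their asymptotics are found in Section 6. Section 7 deals with the conductance. A Plancherel formula for invariant kernels is proved in the appendix.

\section{Preliminaries}

\subsection{Quaternionic matrices}

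Write the quaternions as $\HH=\C\oplus\jj\C$, with scalars acting on column vectors from the right. A $k\times k$ quaternionic matrix $A$ is then also a $2k\times2k$ complex matrix. The determinant of the latter is non-negative, and we denote its square root by $|A|$. We have $|AB|=|A||B|$ and, also for rectangular matrices, $|1+AB|=|1+BA|$. If $A$ is triangular then $|A|$ is the product of the moduli of the diagonal entries. Multiplication by $A$ scales Lebesgue measure on $\HH^k$ by $|A|^4$.

Every non-zero imaginary quaternion $b$ has the form $\bar s\,i\,s$. The image of Lebesgue measure on $\HH$ under $\phi\mapsto y=\bar\phi\, b\,\phi\in\Im\HH=\R^3$ is rotation invariant, and on comparing volumes of balls we see that it equals
\be\label{hopf}
\frac\pi4\,|b|^{-2}\,\frac{dy}{|y|}.
\ee

\subsection{The network model}

Fix $0<u<1$. There are $2n$ vertical wires, indexed by $j\in\Z/2n\Z$. Wire $j$ carries an upward amplitude $\alpha_j\in\C$ and a downward amplitude $\beta_j\in\C$. One {\em period} consists of a layer in which wires $j$ and $j+1$ meet at a node for every odd $j$, followed by a layer in which they meet for every even $j$. The nodes form a square lattice turned through $45^\circ$, and $L$ periods make a cylinder of circumference $n$ and length $L$.

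The amplitudes below a node (unprimed) and above it (primed) are related by
\be\label{S}
\begin{pmatrix}-\beta_j\\-\beta_{j+1}\\ \alpha_j'\\ \alpha'_{j+1}\end{pmatrix}
=\Theta\begin{pmatrix}0&\sqrt p&-\sqrt q&\sqrt r\\ -\sqrt p&0&-\sqrt r&-\sqrt q\\ \sqrt q&\sqrt r&0&-\sqrt p\\ -\sqrt r&\sqrt q&\sqrt p&0\end{pmatrix}\Theta
\begin{pmatrix}\alpha_j\\ \alpha_{j+1}\\ \beta_j'\\ \beta'_{j+1}\end{pmatrix},
\ee
where $r=1-p-q$ and $\Theta=\diag(e^{i\theta_1},\ldots,e^{i\theta_4})$. The scattering matrix is unitary and antisymmetric, which is the defining symmetry of the symplectic class. Different nodes are independent. At each node the four phases are independent and uniform, and $(p,q)$ is independent of them with density
\be\label{law}
u(1-u)\,(1-p)^{-1-u}(1-q)^{u-2},\qquad p,q>0,\quad p+q<1.
\ee
A quarter turn exchanges $p$ with $q$, hence $u$ with $1-u$. The isotropic case \eqref{iso} is $u=1/2$.

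\subsection{Transfer matrices}

Set $\phi_j=\alpha_j+\jj\beta_j$, and write $\sqrt p=\tanh X$ and $\sqrt q=\cos\vartheta/\cosh X$, with $0<\vartheta<\pi/2$. Solving \eqref{S} for the primed amplitudes gives $(\phi'_j,\phi'_{j+1})^t=M(\phi_j,\phi_{j+1})^t$, where
\be\label{M}
M=\begin{pmatrix}e^{i\theta_3}&0\\0&e^{i\theta_4}\end{pmatrix}
\begin{pmatrix}\cos\vartheta&\sin\vartheta\\-\sin\vartheta&\cos\vartheta\end{pmatrix}
\begin{pmatrix}\cosh X&\jj\sinh X\\-\jj\sinh X&\cosh X\end{pmatrix}
\begin{pmatrix}e^{i\theta_1}&0\\0&e^{i\theta_2}\end{pmatrix}.
\ee
Since $i$ and $\jj$ anticommute,
\be\label{cons}
M^*iM=MiM^*=i.
\ee

\begin{lem}\label{node}
We have $\E\log\|M\|<\infty$, and $M^{-1}$ has the same law as $M$. The quaternion $\zeta=M_{12}^{-1}M_{11}$ has density proportional to $|i+\zeta i\bar\zeta|^{-2-u}$, and $|i+\zeta i\bar\zeta|=|M_{12}|^{-2}$.
\end{lem}
\begin{proof}
In the variables $s=\sinh^2X$ and $t=\sin^2\vartheta$, the law \eqref{law} becomes $u(1-u)(s+t)^{u-2}\,ds\,dt$ on $(0,\infty)\times(0,1)$. Hence $\log\|M\|=X$ is integrable. The two middle factors in \eqref{M} commute and are inverted by conjugation with $\diag(1,-1)$, which gives the second claim. The last identity is the $(1,1)$ entry of $MiM^*=i$.

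Write $\zeta=\zeta_1+\jj\zeta_2$. Because of $\theta_1$ and $\theta_2$, the arguments of $\zeta_1$ and $\zeta_2$ are independent and uniform given their moduli. The moduli are determined by
$$a=|\zeta|^2=\frac{1+s-t}{s+t},\qquad b=|i+\zeta i\bar\zeta|=\frac1{s+t},$$
since $b^2=1+a^2+2(|\zeta_1|^2-|\zeta_2|^2)$. This relation also shows that the image of Lebesgue measure on $\HH$ is proportional to $b\,da\,db$ on $|1-a|<b<1+a$. That region corresponds to $s>0$, $0<t<1$, and $b^{-2-u}\,b\,da\,db=2(s+t)^{u-2}\,ds\,dt$.
\end{proof}

\subsection{Lyapunov exponents and conductance}

The transfer matrices $\Pi_1,\Pi_2,\ldots$ of successive periods are independent and identically distributed elements of $GL(2n,\HH)$. By \eqref{cons}, the quaternionic singular values of $\Pi_L\cdots\Pi_1$ have the form $e^{\pm x_m}$, with $0\le x_1\le\cdots\le x_n$. By the subadditive ergodic theorem, the Lyapunov exponents
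$$\gamma_m=\lim_{L\to\infty}x_m/L,\qquad 1\le m\le n,$$
exist almost surely and in mean, and are not random. The {\em localisation length} is $\xi_n=1/\gamma_1$.

The transmission matrix $\tau$ is the complex $2n\times2n$ matrix which maps the upward amplitudes at the bottom of the cylinder to those at the top, when nothing enters from the top. Its singular values are the numbers $1/\cosh x_m$, each taken twice; see~\cite{been}. The {\em conductance} is
$$\G(n,L)=\tr\tau^*\tau\le 2n .$$

\section{Invariant kernels}\label{kernels}

Fix $1\le k\le n$, and let $\X$ be the space of invertible $k\times k$ quaternionic matrices with $x^*=-x$. The group $G=GL(k,\HH)$ acts transitively on $\X$ by $x[g]=g^*xg$, with invariant measure $\mu(dx)=|x|^{-2k-1}dx$. We take $e=iI$ as base point.

For real $v$ with $|v|<1/2$, define
$$W_v(x,y)=|x|^{-1}|y|^{-1}\,(|y|/|x|)^{v-k-1/2}$$
and, integrating over row vectors $\phi$,
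$$(K_vF)(x)=\int_{\HH^k}W_v(x,x+\phi^*i\phi)\,F(x+\phi^*i\phi)\,d\phi .$$
This operator commutes with the action of $G$. Replacing $\phi$ by $\jj\phi$ changes the sign of $\phi^*i\phi$, and it follows that the transpose of $K_v$ with respect to $\mu$ is $K_{-v}$.

Almost every $x\in\X$ has a unique factorisation $x=\diag(d_1,\ldots,d_k)[\eta]$, with $\eta$ upper unitriangular and $d_a\in\Im\HH$. Here $|d_1\cdots d_a|=|x^{(a)}|$, where $x^{(a)}$ is the upper left $a\times a$ block. Let
$$\Lambda=\{\lambda+i(\ell+\tfrac12):\ \lambda\in\R,\ \ell=0,1,2,\ldots\},$$
with Lebesgue measure on each line. For $\nu\in\Lambda^k$, with $\nu_a=\lambda_a+i(\ell_a+\frac12)$, define the power functions
$$\psi(x)=\prod_{a=1}^k|d_a|^{2a-k-1},\qquad
\psi_\nu(x)=\psi(x)\prod_{a=1}^k|d_a|^{i\lambda_a}P_{\ell_a}(\cos\angle(d_a,i)),$$
where $P_\ell$ is the Legendre polynomial.

\begin{lem}\label{eigen}
At every $x$ which has such a factorisation, $K_v\psi_\nu$ converges absolutely and
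$$K_v\psi_\nu=\prod_{a=1}^k\frac{\pi^2}{(\nu_a-iv)(\bar\nu_a-iv)}\;\psi_\nu .$$
\end{lem}
\begin{proof}
By invariance we may assume that $x$ is diagonal. Let $d'_a$ be the diagonal factors of $y=x+\phi^*i\phi$, and put $t_a=|d_a'|/|d_a|$. Taking successive Schur complements, we find
$$d_a'=d_a+\bar\phi_ab_{a-1}\phi_a,\qquad b_0=i,\qquad b_a=b_{a-1}\bigl(1-\phi_a(d_a')^{-1}\bar\phi_ab_{a-1}\bigr).$$
Each $b_a$ is imaginary, and $|b_a|=|b_{a-1}|/t_a$. Applying \eqref{hopf} to $\phi_k,\ldots,\phi_1$ in turn shows that the image of $d\phi$ under $\phi\mapsto d'$ has density $\prod_a\frac\pi4\,t_a^{2(k-a)}|d_a-d_a'|^{-1}$. Hence the image of $W_v(x,y)\,\psi(y)\psi(x)^{-1}d\phi$ has density
$$\prod_{a=1}^k\frac\pi4\,\frac{(|d_a||d_a'|)^{1/2}}{|d_a-d_a'|}\;t_a^v\;|d_a'|^{-3}.$$
This reduces the claim to $k=1$. With $s=\log(|d'|/|d|)$, the multipole expansion reads
$$\frac{(|d||d'|)^{1/2}}{|d-d'|}=\sum_{\ell\ge0}e^{-(\ell+1/2)|s|}P_\ell(\cos\angle(d,d')).$$
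The eigenvalue is therefore
$$\frac\pi4\cdot\frac{4\pi}{2\ell+1}\int_\R e^{-(\ell+1/2)|s|+(v+i\lambda)s}\,ds=\frac{\pi^2}{(\ell+\frac12)^2+(\lambda-iv)^2},$$
as claimed. The case $\ell=\lambda=0$ gives absolute convergence.
\end{proof}

A measurable function $f$ on $\X\times\X$ is an {\em invariant kernel} if $f(x[g],y[g])=f(x,y)$ for all $g\in G$. For such a kernel, let
$$\|f\|_1=\int|f(e,y)|\,\psi(y)\,\mu(dy),\qquad \hat f(\nu)=\int f(e,y)\,\psi_\nu(y)\,\mu(dy).$$
Note that $|\hat f|\le\|f\|_1$. To integrate over pairs $(x,y)$ modulo $G$, we use a function $\omega\ge0$ such that $\int_G\omega(x[g],y[g])\,dg=1$ almost everywhere, and set
$$\langle f,f'\rangle=\iint\omega\, f\bar f'\,d\mu\,d\mu .$$
This does not depend on the choice of $\omega$. Finally, define
$$\Delta(\nu)=\prod_a|\nu_a-\bar\nu_a|\ \prod_{a<b}|\nu_a-\nu_b|^2\,|\nu_a-\bar\nu_b|^2 .$$

\begin{prop}\label{planch}
Such a function $\omega$ exists. There is a constant $C_k>0$ such that
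\be\label{pl}
\langle f,f'\rangle=C_k\int_{\Lambda^k}\hat f(\nu)\,\overline{\hat f'(\nu)}\,\Delta(\nu)\,d\nu
\ee
for all non-negative invariant kernels with $\|f\|_1,\|f'\|_1<\infty$ and $\hat f,\hat f'\in L^2(\Delta\,d\nu)$.
\end{prop}

This is proved in Appendix~\ref{app}.

\section{Stationary measures}\label{stat}

We begin with a single node. Let $x\in\X$, let $\Psi$ be a $2\times k$ matrix with rows $\phi_1,\phi_2$, and let $\phi_1'$ be the first row of $M\Psi$. Put
$$y=x+\phi_1^*i\phi_1,\qquad y'=x+(\phi_1')^*i\phi_1',\qquad w=x+\Psi^*i\Psi .$$
By \eqref{cons}, $w$ is unchanged when $\Psi$ is replaced by $M\Psi$. The following exchange relation plays the part of the Burke property in~\cite{noc}.

\begin{lem}\label{burke}
If $v'-v=u$, and $y$ and $w$ are invertible, then
$$\E\,W_v(x,y')\,W_{v'}(y',w)=W_{v'}(x,y)\,W_v(y,w).$$
\end{lem}
\begin{proof}
The claim is that
\be\label{local}
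\E\,|y'|^{-2-u}=|x|^{-u}|y|^{-2+u}|w|^{-u}.
\ee
Let $B=\Psi x^{-1}\Psi^*-iI$, a skew-Hermitian $2\times2$ matrix. The identity $|1+AB|=|1+BA|$, together with $MiM^*=i$, gives
$$|y|=|x||B_{11}|,\qquad |w|=|x||B|,\qquad |y'|=|x|\,|(MBM^*)_{11}|=|x|\,|M_{12}|^2\,|B(\zeta)|,$$
where $B(\zeta)=(\zeta,1)B(\zeta,1)^*$. By Lemma~\ref{node}, the power of $|M_{12}|$ cancels the density of $\zeta$, so that
$$\E\,|y'|^{-2-u}=|x|^{-2-u}\int_\HH|B(\zeta)|^{-2-u}d\zeta\ \Big/\int_\HH|i+\zeta i\bar\zeta|^{-2-u}d\zeta .$$
Completing the square, $B(\zeta)=(\zeta+\zeta_0)B_{11}\overline{(\zeta+\zeta_0)}+B'$, where $B'$ is imaginary and $|B'|=|B|/|B_{11}|$. Choose quaternions $s,t$ with $si\bar s=B'$ and $tB_{11}\bar t=i$, and substitute $\zeta+\zeta_0=s\zeta't$. The ratio of the two integrals is then seen to be
$$|s|^4|t|^4|B'|^{-2-u}=|B_{11}|^{-2+u}|B|^{-u},$$
which is \eqref{local}.
\end{proof}

To close up around the cylinder we introduce a twist $z>1$, which will be removed later. Let $\Phi$ be a $2n\times k$ matrix with rows $\phi_1,\ldots,\phi_{2n}$, and extend the rows to $j\in\Z$ by $\phi_{j+2n}=z\phi_j$. Define
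$$D_j=\sum_{l\le j}\phi_l^*i\phi_l .$$
The sum converges, $D_{j+2n}=z^2D_j$, and all $D_j$ are invertible for almost every $\Phi$.

A node at position $j$ acts on $(\phi_j,\phi_{j+1})$ and its periodic copies. In particular the node at $j=2n$ acts on $(\phi_{2n},z\phi_1)$. This defines transfer matrices $\Pi_s(z)$, with $\Pi_s(1)=\Pi_s$. A node at $j$ preserves Lebesgue measure $d\Phi$ and, by \eqref{cons}, it changes $D_l$ only for $l\equiv j$ modulo $2n$.

For $-1<u<1$, let $v_j=(-1)^ju/2$ and
\be\label{rho}
\rho_u(\Phi)=\prod_{j=1}^{2n}W_{v_j}(D_{j-1},D_j).
\ee
The measure $\rho_u\,d\Phi$ is invariant under $\Phi\mapsto\Phi g$ for $g\in G$. It therefore induces an absolutely continuous measure on the Grassmannian of quaternionic $k$-planes in $\HH^{2n}$. Denote its total mass by $Z_k(u,z)$.

A node sends a density $\rho(\Phi)$ to $\E\rho(M^{-1}\Phi)=\E\rho(M\Phi)$. By Lemma~\ref{burke}, if $v_{j+1}-v_j=u$ then a node at $j$ simply exchanges $v_j$ and $v_{j+1}$ in \eqref{rho}. This also holds for $j=2n$, since $W_v(D_0,D_1)=z^{4k}W_v(D_{2n},D_{2n+1})$. We have thus shown the following.

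\begin{prop}\label{stationary}
The odd layer maps $\rho_u\,d\Phi$ to $\rho_{-u}\,d\Phi$, and the even layer maps $\rho_{-u}\,d\Phi$ back to $\rho_u\,d\Phi$.
\end{prop}

Next we compute the total mass.

\begin{prop}\label{mass}
For $-1<u<1$, the mass $Z_k(u,z)$ is finite, and
\be\label{Z}
Z_k(u,z)=C\int_{\Lambda^k}\prod_{a=1}^k\frac{z^{-2i\lambda_a}}{|\nu_a^2+u^2/4|^{2n}}\;\Delta(\nu)\,d\nu ,
\ee
where $C>0$ depends only on $k$, $n$ and $z$.
\end{prop}
\begin{proof}
The map $\Psi\mapsto\Psi^*i\Psi$, from $n\times k$ matrices to skew-Hermitian matrices, is a submersion wherever $\Psi$ has rank $k$, hence almost everywhere. Integrating over its fibres, we see that the operators $K_{v_1}\cdots K_{v_n}$ and $K_{v_{n+1}}\cdots K_{v_{2n}}$ have non-negative invariant kernels $f_1$ and $f_2$ with respect to $\mu$.

Now apply this map to the upper and lower halves of $\Phi$. The images are $D_n-D_0$ and $z^2D_0-D_n$, which is an invertible linear function of $(D_0,D_n)$. So the image of $\rho_u\,d\Phi$ under $\Phi\mapsto(D_0,D_n)$ is, up to a factor independent of $u$,
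$$f_1(x,y)\,f_2(y,z^2x)\,\mu(dx)\,\mu(dy).$$
Hence $Z_k$ is proportional to $\langle f_1,f_3\rangle$, where $f_3(x,y)=f_2(y,z^2x)$. Recalling that the transpose of $K_v$ is $K_{-v}$, Lemma~\ref{eigen} shows that $\|f_1\|_1$ and $\|f_3\|_1$ are finite and
$$\hat f_1(\nu)\,\overline{\hat f_3(\nu)}=\prod_{a=1}^kz^{-2i\lambda_a}\prod_{j=1}^{2n}\frac{\pi^2}{(\nu_a-iv_j)(\bar\nu_a-iv_j)} .$$
Both transforms are $O(\prod_a|\nu_a|^{-2n})$, while $\Delta(\nu)=O(\prod_a|\nu_a|^{4k-3})$. Since $k\le n$ and $|\nu|^{-3}$ is integrable on $\Lambda$, Proposition~\ref{planch} applies and gives \eqref{Z}.
\end{proof}

Let $I_k(u)$ denote the integral in \eqref{Z} at $z=1$, and put $I_0=1$.

\begin{thm}\label{lyap}
For $0\le k\le n$,
$$\gamma_{n-k+1}+\cdots+\gamma_n=\frac1n\,\frac{d}{du}\log I_k(u).$$
\end{thm}
\begin{proof}
Let $k\ge1$, and write $\Gamma(z)$ for the sum of the $k$ largest quaternionic Lyapunov exponents of the matrices $\Pi_s(z)$. First suppose $z>1$. Choose $\Phi_0$, independently of these matrices, so that its column span has the law induced by $\rho_u/Z_k$. Let $\Phi_s=\Pi_s(z)\Phi_{s-1}$. By Proposition~\ref{stationary}, the spans form a stationary sequence.

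If $A$ has singular values $s_1\ge s_2\ge\cdots$ and $\Phi$ is a uniformly random orthonormal $k$-frame, then $|\Phi^*A^*A\Phi|^{1/2}/(s_1\cdots s_k)$ is at most $1$. It is at least the value of $|\cdot|$ on a $k\times k$ block of a uniform frame, a positive random variable whose law does not depend on $A$. As our initial law is absolutely continuous, it follows that $s^{-1}\log|\Phi_s^*\Phi_s|\to2\Gamma(z)$ in probability.

Let $V(\Phi)=\log|D_1|+\log|D_3|+\cdots+\log|D_{2n-1}|$. The difference $V(\Phi)-n\log|\Phi^*\Phi|$ depends only on the span. By stationarity, then, $V(\Phi_s)/s\to2n\Gamma(z)$ in probability.

Now $\rho_u=\rho_0e^{-uY}$, where $Y$ is a function of the span and $Y-V$ involves only the $D_j$ with $j$ even. During an even layer $V$ is constant, and during an odd layer it has the same increment as $Y$. By Proposition~\ref{mass}, $Y$ has exponential moments under $\rho_{\pm u}/Z_k$, and its mean is $\mp\partial_u\log Z_k(u,z)$, because $Z_k$ is even in $u$. So the increments of $V(\Phi_s)$ are stationary and integrable, with mean $2\partial_u\log Z_k$. Therefore
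$$\Gamma(z)=n^{-1}\partial_u\log Z_k(u,z).$$
By dominated convergence in \eqref{Z}, the right side tends to $n^{-1}\partial_u\log I_k(u)$ as $z\downarrow1$.

It remains to identify this limit with $\Gamma(1)$. As a complex $4n\times4n$ matrix, $\Pi_s(z)$ is a Laurent polynomial in $z$. Thus $2\Gamma(z)$ extends to $z\in\C\setminus\{0\}$ as the decreasing limit, along powers of two, of the subharmonic functions $L^{-1}\E\log\|\wedge^{2k}\Pi_L(z)\cdots\Pi_1(z)\|$. So it is subharmonic, as in~\cite{cs}. A line segment in the plane is not thin at its endpoints \cite[Theorem 3.8.3]{rans}, which means that $\Gamma(1)=\limsup_{z\downarrow1}\Gamma(z)$.
\end{proof}

\section{Pfaffian formulas}

In this section $\propto$ denotes equality up to a non-zero factor which depends only on the sizes of the matrices. For the moment, let $v_1,\ldots,v_{2n}$ be distinct points of $(-1/2,1/2)$. Put $Q(\nu)=\prod_j(\nu-iv_j)$ and
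$$I_k=\int_{\Lambda^k}\prod_{a=1}^k\frac1{Q(\nu_a)Q(\bar\nu_a)}\;\Delta(\nu)\,d\nu .$$
This is continuous in the $v_j$ and reduces to $I_k(u)$ when $v_j=(-1)^ju/2$.

Up to a constant, $\Delta(\nu)$ is the Vandermonde determinant of $\bar\nu_1,\nu_1,\ldots,\bar\nu_k,\nu_k$. By de Bruijn's formula~\cite{deb},
$$I_k\propto\Pf\bigl[\mathcal B(\nu^r/Q,\nu^s/Q)\bigr]_{0\le r,s<2k},\qquad
\mathcal B(g,h)=\int_\Lambda\bigl(g(\bar\nu)h(\nu)-g(\nu)h(\bar\nu)\bigr)d\nu .$$
The functions $\nu^r/Q$ with $r<2n$ span the same space as the fractions $1/(\nu-iv_j)$. Write $t_j=\pi v_j/2$. Integrating by residues on each line of $\Lambda$,
$$\mathcal B\Bigl(\frac1{\nu-iv_j},\frac1{\nu-iv_l}\Bigr)
=\sum_{\ell\ge0}\Bigl(\frac{2\pi}{2\ell+1+v_j-v_l}-\frac{2\pi}{2\ell+1-v_j+v_l}\Bigr)=\pi^2A_{jl},$$
where $A_{jl}=\tan(t_l-t_j)$. Schur's Pfaffian identity~\cite{schur} states that $\Pf A=\prod_{j<l}A_{jl}$. The change of basis contributes the inverse of a Vandermonde determinant, so
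\be\label{In}
I_n\propto\prod_{j<l}\frac{\tan(t_l-t_j)}{t_l-t_j}.
\ee
Applying Schur's identity to the principal minors of $A$ also gives
$$(A^{-1})_{jl}=C_jC_l\tan(t_l-t_j),\qquad C_j=\prod_{l\ne j}\cot(t_j-t_l).$$

Now let $k=n-m$. Consider the functionals $h\mapsto\sum\operatorname{Res}\nu^rh(\nu)$, for $0\le r<2m$. On $\nu^s/Q$ they take the value $0$ if $r+s<2n-1$ and $1$ if $r+s=2n-1$. So they are related by a unitriangular matrix to the last $2m$ elements of the basis dual to $(\nu^s/Q)$. On $1/(\nu-iv_j)$ they take the values $(iv_j)^r$. By Jacobi's identity, the Pfaffian of a principal block of an antisymmetric matrix, divided by the full Pfaffian, is up to sign the Pfaffian of the complementary block of the inverse. Hence
\be\label{minor}
I_{n-m}/I_n\propto\Pf[\mathcal M(x^r,x^s)]_{0\le r,s<2m},
\ee
where, for polynomials $g$ and $h$,
$$\mathcal M(g,h)=\sum_{j,l}g(t_j)(A^{-1})_{jl}h(t_l)
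=\oint\!\!\oint g(x)h(y)\tan(y-x)F(x)F(y)\,\frac{dx\,dy}{(2\pi i)^2}.$$
Here $F(x)=(-1)^n\prod_j\cot(x-t_j)$, and the contours surround the $t_j$ within the strip $|\Re x|<\pi/4$.

In this form we can specialise to $v_j=(-1)^ju/2$. From now on, let
$$c=\cos(\pi u/2),\qquad E(s)=1-\left(\frac{\cosh2s-c}{\cosh2s+c}\right)^n .$$
Then $F(x)=((\cos2x+c)/(\cos2x-c))^n$, and we note that
$$F(x\pm\pi/2)=1/F(x),\qquad F(\pm\pi/2+is)=1-E(s).$$
We may replace $F$ by $F-1$ in the double integral. As $F-1$ decays exponentially when $|\Im x|\to\infty$, each contour can then be opened into the two lines $\Re x=\pm\epsilon$, where $\pi u/4<\epsilon<\pi/4$.

Write $\delta h(x)=h(x+\pi/2)-h(x-\pi/2)$. For $\Re x=\pm\epsilon$, move the two $y$-lines out to $\Re y=\pi/2$ and $\Re y=-\pi/2$. This crosses one pole of the tangent, at $y=x\mp\pi/2$, and the $y$-integral becomes
\be\label{inner}
h(x\mp\pi/2)\Bigl(\frac1{F(x)}-1\Bigr)-\frac1{2\pi}\int_\R\delta h(is)\cot(x-is)E(s)\,ds .
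\ee
We multiply by $g(x)(F(x)-1)$ and integrate in $x$. For the first term of \eqref{inner}, use $(F-1)(1/F-1)=(1-F)+(1-1/F)$. Move the lines to $\Re x=\pm\pi/2$ for $1-F$, and to $\Re x=0$ for $1-1/F$. For the second term, move them to $\Re x=\pm\pi/2$. No further poles are crossed, and we obtain
\begin{align*}
\mathcal M(g,h)={}&\frac1{2\pi}\int(h\,\delta g-g\,\delta h)(is)\,E(s)\,ds\\
&+\frac{i}{4\pi^2}\iint\delta g(it)\,\delta h(is)\tanh(s-t)\,E(t)E(s)\,dt\,ds .
\end{align*}

To put this in real form, set $a(s)=g(is)$ and $b(s)=h(is)$, and write
$$a^\sharp(s)=\frac{a(s+i\pi/2)-a(s-i\pi/2)}{i\pi}.$$
Then $\mathcal M(g,h)=\frac i4\N(a,b)$, where
\be\label{N}
\N(a,b)=2\int(ab^\sharp-a^\sharp b)E\,ds-\iint a^\sharp(t)\,b^\sharp(s)\tanh(s-t)\,E(t)E(s)\,dt\,ds .
\ee
In particular $\N(1,s)=2\int E$. Combining \eqref{minor} with Theorem~\ref{lyap}, we arrive at the exact solution.

\begin{thm}\label{main}
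For $0<u<1$ and $1\le m\le n$,
$$\gamma_1+\cdots+\gamma_m=\frac{\pi}{2n}\tan\Bigl(\frac{\pi u}2\Bigr)\;c\frac{d}{dc}\log\bigl|\Pf[\N(s^r,s^{r'})]_{0\le r,r'<2m}\bigr| .$$
In particular,
$$\frac1{\xi_n}=\frac{\pi}{2n}\tan\Bigl(\frac{\pi u}2\Bigr)\;c\frac{d}{dc}\log\int_0^\infty\left[1-\left(\frac{\cosh t-c}{\cosh t+c}\right)^n\right]dt .$$
\end{thm}

\begin{rem}
By \eqref{In}, $I_n(u)\propto(\tan(\pi u/2)/u)^{n^2}$, and so
$$\gamma_1+\cdots+\gamma_n=n\Bigl(\frac{\pi}{\sin\pi u}-\frac1u\Bigr)=2n\,\E\log\cosh X .$$
This provides a check. For any law of $(p,q)$ with $\E X<\infty$, averaging over the phases shows that the sum of all the exponents is $2n\,\E\log\cosh X$; compare~\cite{abj1}.
\end{rem}

\section{Wide cylinders}

We now let $n\to\infty$, with $u$ and $m$ fixed. Put $R=\frac12\log n$, $\dot E=c\,\partial_cE$ and $w=2nc/\cosh2s$. For $n\ge2$,
\be\label{bounds}
1-e^{-w}\le E\le\min(1,w),\qquad 0\le\dot E\le we^{-w/2}.
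\ee
Also,
\be\label{edge}
E(R+s)\to1-\exp(-4ce^{-2s}),\qquad \dot E(R+s)\to4ce^{-2s}\exp(-4ce^{-2s}),
\ee
and the second limit has integral $1/2$. Hence, in the rescaled variable $s/R$, the function $E$ converges to the indicator of $[-1,1]$ in $L^1$ with any polynomial weight. Likewise the image of the measure $\dot E(s)\,ds$ converges to $\frac12(\delta_{-1}+\delta_1)$, with all moments.

For $\rho>0$, let $\N_\rho$ be the form obtained from \eqref{N} when $E$ is replaced by the indicator of $[-\rho,\rho]$, the operation $\sharp$ by differentiation, and $\tanh$ by the sign function. Integrating by parts,
$$\N_\rho(a,b)=\int_{-\rho}^\rho(ab'-a'b)\,ds+a(-\rho)b(\rho)-a(\rho)b(-\rho).$$
Take $a_r(s)=(s/R)^r$, so that $Ra_r^\sharp(Rs)\to rs^{r-1}$ coefficientwise. The limits just described give
$$\N(a_r,a_{r'})\to\N_1(s^r,s^{r'}),\qquad R\,c\,\partial_c\N(a_r,a_{r'})\to\tfrac12\,\partial_\rho\N_\rho(s^r,s^{r'})\big|_{\rho=1}.$$
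For the second of these, one first does the integral against $E$ in the double integral; the result converges uniformly to a continuous function of the remaining variable.

By homogeneity, $\Pf[\N_\rho(s^r,s^{r'})]_{r,r'<2m}$ is $\rho^{m(2m-1)}$ times its value at $\rho=1$. That value is positive, since by de Bruijn's formula it is $1/m!$ times
$$\int_{[-1,1]^m}\prod_{a<b}(s_a-s_b)^4\,ds+2m\int_{[-1,1]^{m-1}}\prod_{a<b}(s_a-s_b)^4\prod_a(1-s_a^2)^2\,ds .$$
So the logarithmic derivative in Theorem~\ref{main} is asymptotic to $m(2m-1)/(2R)$.

For $m=1$ we can say more. By \eqref{bounds} and \eqref{edge}, $\int E=\log(4cn)+\gamma_E+o(1)$, where $\gamma_E$ is Euler's constant. Since $\dot E\tanh2s=-E'/2$, we have $\int\dot E\,|\tanh2s|=E(0)$. As $1-|\tanh2s|\le(w/2nc)^2$, it follows from \eqref{bounds} that $\int\dot E=1+O(n^{-2})$. Taking differences in $m$, we have proved the following.

\begin{thm}\label{asym}
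For $0<u<1$ and each fixed $m$, as $n\to\infty$,
$$\gamma_m\sim(4m-3)\,\frac{\pi\tan(\pi u/2)}{2n\log n}.$$
Moreover,
$$\frac{\xi_n}n=\frac2\pi\cot\Bigl(\frac{\pi u}2\Bigr)\Bigl(\log\bigl(4n\cos(\pi u/2)\bigr)+\gamma_E+o(1)\Bigr).$$
\end{thm}

\section{Conductance}

To pass from infinite cylinders to finite ones, we use an averaging inequality whose constant does not depend on the dimension. It is in the spirit of the weak $L^1$ bounds in~\cite{aenss}. In this section $\|\cdot\|$ is the Hilbert--Schmidt norm, and $\E_\theta$ is the average over a uniform angle.

\begin{lem}\label{phase}
Let $A$ be a strict contraction of $\C^d$, and $R_\theta=(1-e^{i\theta}A)^{-1}$. For invertible matrices $B_1,B_2$ and $1\le l\le d$,
$$\E_\theta\log\|\wedge^l(B_2R_\theta B_1)\|\le\log\|\wedge^lB_2\|+\log\|\wedge^lB_1\|+C_0l,$$
where $C_0=\log2+\gamma_E$.
\end{lem}
\begin{proof}
Let $U_1,U_2$ be $d\times l$ matrices with orthonormal columns. Compress $(1-\zeta A)^{-1}$ to the span of these columns, which has dimension at most $2l$. For $|\zeta|\le1$ the compression $\tilde R(\zeta)$ has Hermitian part at least $1/2$, so all its singular values are at least $1/2$. Hence $|\det U_2^*R_\theta U_1|\le2^l|\det\tilde R(e^{i\theta})|$. The function $\log|\det\tilde R|$ is harmonic and vanishes at $0$. It follows that, for arbitrary $U_1,U_2$ of rank $l$,
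\be\label{compress}
\E_\theta\log|\det U_2^*R_\theta U_1|\le l\log2+\tfrac12\log\det U_1^*U_1+\tfrac12\log\det U_2^*U_2 .
\ee

If $g$ is a standard complex Gaussian vector and $B$ is a linear map, then concavity of the logarithm gives $\E\log|Bg|^2\ge\log\|B\|^2-\gamma_E$. Let $G_1,G_2$ be independent standard complex Gaussian $d\times l$ matrices. Applying this inequality to their $2l$ columns in turn,
$$\E\log|\det G_2^*BG_1|\ge\log\bigl(l!\,\|\wedge^lB\|\bigr)-l\gamma_E .$$
Now take $B=B_2R_\theta B_1$, and use \eqref{compress} with $U_1=B_1G_1$ and $U_2=B_2^*G_2$. Since $\E\det U_j^*U_j=l!\,\|\wedge^lB_j\|^2$, Jensen's inequality completes the proof.
\end{proof}

Stack two independent cylinders, with transmission matrices $\tau_1$ (below) and $\tau_2$ (above), and let $r_1,r_2$ be their reflection matrices seen from the interface. The law of the stack is unchanged if a common uniform phase is inserted in all the wires at the interface. Up to a phase, its transmission matrix is then
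\be\label{stack}
\tau=\tau_2R_\theta\tau_1,\qquad A=r_1r_2 .
\ee
By Lemma~\ref{phase}, $\E\log\|\wedge^{2m}\tau\|+2mC_0$ is a subadditive function of the length $L$. Divided by $L$, it tends to $-2(\gamma_1+\cdots+\gamma_m)$, so by Fekete's lemma it is at least $-2L(\gamma_1+\cdots+\gamma_m)$ for every $L$. On the other hand $\|\wedge^l\tau\|^2\le\G^l/l!\le(e\G/l)^l$. Therefore, for all $L$ and $m\le n$,
\be\label{lower}
\E\log\G(n,L)\ge\log(2m)-\frac{2L}m(\gamma_1+\cdots+\gamma_m)-1-2C_0 .
\ee

We need one more consequence of \eqref{stack}. Unitarity gives $\tau_2^*\tau_2=1-r_2^*r_2\le1-A^*A$, and
$$\E_\theta R_\theta^*(1-A^*A)R_\theta=\sum_{j\ge0}(A^*)^j(1-A^*A)A^j\le1 .$$
So $\E_\theta\|\tau\|^2\le\|\tau_1\|^2$, and in the same way $\E_\theta\|\tau\|^2\le\|\tau_2\|^2$. For a stack of $N$ independent cylinders of length $L$, with conductances $\G_1,\ldots,\G_N$, we insert a phase at every interface and apply these two inequalities on either side of the worst conductor. With Jensen's inequality, this gives
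\be\label{min}
\E\log\G(n,NL)\le\E\log\min_j\G_j .
\ee

\begin{thm}\label{cond}
For $0<u<1$ and every $a>0$, the conductance $\G(n,\lceil an\rceil)$ tends to infinity in probability as $n\to\infty$.
\end{thm}
\begin{proof}
Fix $m$, and take $L=\lceil an\rceil$ and $N=\lfloor(\log n)/m\rfloor$. By \eqref{lower} and Theorem~\ref{asym},
$$\liminf_{n\to\infty}\E\log\G(n,NL)\ge\log m-C,$$
where $C$ depends only on $u$ and $a$. Suppose that, for some $K\ge1$ and $\epsilon>0$, we have $\mathbb P(\G(n,L)\le K)\ge\epsilon$ along a subsequence. Then the right side of \eqref{min} is at most $\log K+(1-\epsilon)^N\log(2n)$, which tends to $\log K$. This is a contradiction once $m$ is large.
\end{proof}

\appendix

\section{Proof of Proposition \ref{planch}}\label{app}

We deduce \eqref{pl} from the Plancherel theorem for $G$. The idea of doing so, when the stabiliser is small enough to integrate tempered matrix coefficients, is that of Sakellaridis and Venkatesh~\cite[Section 6.2]{sv}. The letter $C$ denotes various positive constants.

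\subsection{The Plancherel theorem for the group}

Let $T$, $N$ and $K$ be the diagonal, upper unitriangular and unitary subgroups of $G$, and $\delta(t)=\prod_{a<b}(|t_a|/|t_b|)^4$. We normalise Haar measures so that $dg=dt\,d\eta\,d\kappa$ for $g=t\eta\kappa$, and
\be\label{orbit}
\int_\X F\,d\mu=\int_T\int_NF(e[t\eta])\,\delta(t)\,d\eta\,dt .
\ee
Note that $\psi(x[t\eta])=\delta(t)^{-1/2}\psi(x)$. Put $\chi(\kappa t\eta)=\delta(t)^{-1/2}$. Harish-Chandra's spherical function is $\Xi(g)=\int_K\chi(g\kappa)\,d\kappa$.

The irreducible unitary representations of $T$ are
$$\sigma_\nu(t)=\bigotimes_a|t_a|^{2i\lambda_a}\pi_{\ell_a}(t_a/|t_a|),\qquad \nu_a=\lambda_a+i(\ell_a+\tfrac12),$$
where $\pi_\ell$ is the representation of $SU(2)$ of spin $\ell\in\{0,\frac12,1,\ldots\}$. For a function $m$ on $G$, set
$$\tilde m(\nu;\kappa,\kappa')=\int_T\int_Nm(\kappa^{-1}t\eta\kappa')\,\delta(t)^{1/2}\sigma_\nu(t)\,d\eta\,dt .$$
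This is the integral kernel of $m$ in the principal series induced from $\sigma_\nu$. The group $G$ has a single conjugacy class of Cartan subgroups. So only these representations occur in its Plancherel formula, and the density is the modulus of the product of the positive roots at the infinitesimal character~\cite{hc,wallach}. That is, for $m\in L^1\cap L^2$,
\be\label{HC}
\int_G|m|^2dg=C\int\iint_{K\times K}\|\tilde m(\nu;\kappa,\kappa')\|_{HS}^2\,d\kappa\,d\kappa'\ \Delta(\nu)\,d\nu ,
\ee
where half-integer spins are included. For each $\nu$, the $L^1(K\times K)$ norm of the operator norm of $\tilde m$ is at most $\int|m|\Xi$. By truncation, \eqref{HC} therefore holds whenever $m\in L^2$ and $\int|m|\Xi<\infty$.

\subsection{Convergence lemma}

\begin{lem}\label{conv}
The function $\psi$ is locally integrable on $\X$, and is bounded away from zero on compact sets.
\end{lem}
\begin{proof}
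The second claim is clear from $\psi(x)=|x|^{k-1}\prod_{a<k}|x^{(a)}|^{-2}$.

Let $H=SO^*(2k)$ be the stabiliser of $e$. Let $Y$ be a Hermitian element of its Lie algebra, with eigenvalues $y_1,\ldots,y_{2k}$ on $\C^{2k}$. These are symmetric about zero. Harish-Chandra's estimate \cite[Proposition 7.15]{knapp} reads
$$\Xi(e^Y)\le C(1+\|Y\|)^C\exp\Bigl(-\frac14\sum_{a,b}|y_a+y_b|\Bigr).$$
The complexified Lie algebra of $H$ is $\wedge^2\C^{2k}$, so the density of Haar measure on $H$ in its Cartan decomposition is at most $C\exp(\frac14\sum_{a\ne b}|y_a+y_b|)$. The diagonal terms $a=b$ are left over, and hence $\int_H\Xi<\infty$.

The set $HTN$ is open and of full measure in $G$, and $H\cap TN=U(1)^k$ is compact. So if $F\ge0$ satisfies $F(gt\eta)=\delta(t)^{-1}F(g)$, then $\int_KF(g\kappa)\,d\kappa=C\int_HF$ for every $g\in G$. Taking $F(g')=\chi(hg')\chi(g')$ and integrating over $h\in H$ gives $\int_H\Xi=C(\int_H\chi)^2$, so that $\int_H\chi<\infty$. Taking $F(g')=\psi(e[g'])\chi(g^{-1}g')$ gives
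$$\int_K\psi(e[g\kappa])\,d\kappa=C\int_H\chi(g^{-1}h)\,dh .$$
The right side is bounded for $g$ in a compact set. Thus $\psi$ is integrable over every compact $K$-invariant subset of $\X$.
\end{proof}

\subsection{Test kernels}

For real functions $a,b\in C_c(\X)$, define
$$m_{a,b}(g)=\int a(x)\,b(x[g])\,\mu(dx),\qquad f_{a,b}(x,y)=\int_Ga(x[g])\,b(y[g])\,dg,$$
and
$$a_\kappa(t)=\delta(t)^{1/2}\int_Na(e[t\eta\kappa])\,d\eta .$$
By \eqref{orbit} and Lemma~\ref{conv}, $\int_T|a_\kappa|\le\int|a(x[\kappa])|\psi(x)\mu(dx)\le C$, uniformly in $\kappa\in K$. This justifies the changes in the order of integration below.

The representation $\sigma_\nu$ has a $U(1)^k$-fixed unit vector $e_\nu$ exactly when $\nu\in\Lambda^k$. This vector is unique up to a phase, and $\psi_\nu(e[t\eta])=\delta(t)^{-1/2}\,e_\nu^*\sigma_\nu(t)e_\nu$. Substituting \eqref{orbit} and $dg=dt\,d\eta\,d\kappa$ into the definitions, we find
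\begin{gather*}
\delta(t)^{1/2}\int_Nm_{a,b}(\kappa^{-1}t\eta\kappa')\,d\eta=\int_Ta_\kappa(s)\,b_{\kappa'}(st)\,ds,\\
\hat f_{a,b}(\nu)=\int_K\int_T\int_Ta_\kappa(t)\,b_\kappa(s)\;e_\nu^*\sigma_\nu(st^{-1})e_\nu\,ds\,dt\,d\kappa .
\end{gather*}
Applied to $|a|$ and $|b|$, these formulas show that $\int|m_{a,b}|\Xi$ and $\|f_{a,b}\|_1$ are finite. Let $\hat a(\nu;\kappa)=\int_Ta_\kappa(t)\sigma_\nu(t)^{-1}e_\nu\,dt$. Since $a_\kappa$ is left invariant under $U(1)^k$, the transform $\tilde m_{a,b}$ vanishes unless $\nu\in\Lambda^k$, and for such $\nu$,
\be\label{rankone}
\tilde m_{a,b}(\nu;\kappa,\kappa')=\hat a(\nu;\kappa)\,\hat b(\nu;\kappa')^*,\qquad
\hat f_{a,b}(\nu)=\int_K\hat b(\nu;\kappa)^*\hat a(\nu;\kappa)\,d\kappa .
\ee

By Lemma~\ref{conv}, $|b(x)|\le C\int_K\psi(x[\kappa])\,d\kappa$. Writing $g\kappa=\kappa't\eta$, we also have $\int|a(x)|\psi(x[g\kappa])\,\mu(dx)\le C\chi(g\kappa)$. Together these give $|m_{a,b}|\le C\Xi$, and so $m_{a,b}\in L^2(G)$. Now
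\be\label{unfold}
\iint a(x)\,b(y)\,f_{a',b'}(x,y)\,\mu(dx)\,\mu(dy)=\int_Gm_{a,a'}\,m_{b,b'}\,dg ,
\ee
so the test kernels are locally integrable. Choose non-negative $a_j\in C_c(\X)$ increasing to $1$. If $\epsilon_j>0$ decreases fast enough, then $\sum_j\epsilon_jf_{a_j,a_j}$ is finite almost everywhere, and we may take
$$\omega(x,y)=\sum_j\epsilon_ja_j(x)a_j(y)\Big/\sum_j\epsilon_jf_{a_j,a_j}(x,y).$$

For any locally integrable invariant kernel $h$, unfolding gives
\be\label{test}
\langle h,f_{a,b}\rangle=\iint h(x,y)\,a(x)\,b(y)\,\mu(dx)\,\mu(dy).
\ee
So the left side of \eqref{unfold} is $\langle f_{a,b},f_{a',b'}\rangle$. Applying the polarised form of \eqref{HC} to the right side, and using \eqref{rankone}, proves \eqref{pl} for test kernels.

We will also need the fact that $\hat f_{a,b}\in L^1(\Delta\,d\nu)$. By \eqref{rankone}, $\tilde m_{a,a}$ is a positive operator of rank one, with trace $\int_K|\hat a|^2$. Pair $m_{a,a}$ in \eqref{HC} with $\varphi*\varphi^*$, where $\varphi$ runs through an approximate identity. Fatou's lemma gives
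$$\int_{\Lambda^k}\int_K|\hat a|^2\,d\kappa\,\Delta\,d\nu\le Cm_{a,a}(1),$$
and the claim follows from the Cauchy--Schwarz inequality.

\subsection{General kernels}

Let $\mathcal F$ be the space of invariant kernels for which the norm $\|f\|_1+\langle f,f\rangle^{1/2}$ is finite. It is the intersection of an $L^1$ space and an $L^2$ space, for two equivalent $\sigma$-finite measures on the invariant sets. So every continuous functional on $\mathcal F$ is given by pairing with an invariant kernel $h$. If it annihilates all test kernels then $h=0$, by \eqref{test}. Hence the test kernels span a dense subspace of $\mathcal F$. Since $|\hat f|\le\|f\|_1$, the identity \eqref{pl} extends to $\mathcal F$.

Finally, let $f\ge0$ satisfy $\|f\|_1<\infty$ and $\hat f\in L^2(\Delta\,d\nu)$. The kernels $\min(f,jf_{a_j,a_j})$ belong to $\mathcal F$ and increase to $f$, and their transforms converge uniformly to $\hat f$. Since $\hat f_{a,b}$ is integrable, it follows that $f$ is locally integrable and that \eqref{pl} holds for $f$ and any test kernel $f'$. Thus $|\langle f,f'\rangle|\le C\langle f',f'\rangle^{1/2}$ on the span of the test kernels. By the Riesz representation theorem and \eqref{test}, $\langle f,f\rangle<\infty$. So $f\in\mathcal F$, and the proposition is proved. \qed

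\end{document}
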